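# Expanding box spaces in Hadamard spaces and in UMD spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every box space of a finitely generated linear group coarsely embeds into a Hadamard space. So does every family of Cayley graphs of finite linear groups of bounded degree, with arbitrary generating sets of bounded size. In particular, the super-expanders obtained from $SL_n(\mathbb Z)$ and from the other higher rank lattices all embed into Hadamard spaces.

We also prove that every box space of a hyperbolic group, even one with property (T), coarsely embeds into a UMD Banach space. Hence a box space of a cocompact lattice in a simple Lie group coarsely embeds into a uniformly convex space exactly when the real rank is one.

## 1. Introduction

A map $f$ between metric spaces is a **coarse embedding** if $\rho_-(d(x,y))\le d(f(x),f(y))\le\rho_+(d(x,y))$ for some functions $\rho_\pm$ tending to infinity. The **coarse disjoint union** of finite connected graphs $X_j$ carries the graph metric on each $X_j$, with $d(X_i,X_j)\to\infty$ as $i+j\to\infty$, $i\ne j$. Let $\Gamma$ be finitely generated, and let $(N_j)$ be a decreasing sequence of finite index normal subgroups with trivial intersection. The coarse disjoint union of the Cayley graphs of the $\Gamma/N_j$ is a **box space** of $\Gamma$.

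Khukhro and Valette [KV] showed that expanding box spaces fall into many coarse types. One way to separate such spaces is to ask where they embed. No expander coarsely embeds into Hilbert space, so one turns to its two main generalizations: **Hadamard spaces** (complete CAT(0) spaces) and uniformly convex Banach spaces.

The following question goes back to Gromov (see [MN2, EMN]): is there a family of bounded degree graphs that coarsely embeds into no Hadamard space? The examples of Eskenazis, Mendel and Naor [EMN] have unbounded degree. Natural candidates are the **super-expanders**, which satisfy a Poincaré inequality for every uniformly convex target. Box spaces of higher rank lattices are super-expanders [La, Op, LS]. Our first result rules out these candidates, along with every other box space of a linear group.

A **marked group** is a group with an ordered generating $m$-tuple. Marked groups form a compact space, in which two groups are close if they satisfy the same relations up to a large length.

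**Theorem 1.** *Let $(G_j)$ be finite marked groups on $m$ generators. Assume that each accumulation point $\Gamma$ of this sequence satisfies one of the following:*

*a) $\Gamma$ is linear over some field;*

*b) $\Gamma$ is a-(T)-menable;*

*c) $\Gamma$ acts isometrically on a Hadamard space, with $\sum_g e^{-\delta d(y_0,gy_0)}<\infty$ for some point $y_0$ and some $\delta>0$.*

*Then the coarse disjoint union of the Cayley graphs of the $G_j$ coarsely embeds into a Hadamard space.*

**Corollary 1.** *The following spaces coarsely embed into Hadamard spaces:*

1. *every box space of a finitely generated linear group;*
2. *for fixed $n$ and $m$, every coarse disjoint union of Cayley graphs of finite groups $G_j\le GL_n(\mathbb K_j)$, for arbitrary fields $\mathbb K_j$ and arbitrary generating $m$-tuples;*
3. *the full box space of $SL_n(\mathbb Z)$, $n\ge3$, formed by all its finite quotients.*

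The closest earlier work is that of Gromov [Gr] and Kondo [Ko], who embedded expanders of large girth into Euclidean cones over the graphs themselves. Their argument adapts to groups acting properly and cocompactly on a Hadamard space $Y$, since $N_j\backslash Y$ then has large injectivity radius. It breaks down for $SL_n(\mathbb Z)$, $n\ge3$: every $N_j$ contains distorted elements, and these have translation length zero on every Hadamard space. We remove the thin part by a conformal change that sends it to infinity, using a theorem of Lytchak and Stadler [LySt]. Limit groups were used in a similar spirit, for fibred embeddings, by Mimura and Sako [MS]. We do not settle Gromov's question itself.

For uniformly convex targets, the rank makes a difference. Recall that a Banach space is **UMD** if changing the signs of the differences of a martingale multiplies its $L^2$-norm by at most a constant, the UMD constant. Such a space has an equivalent uniformly convex norm [HNVW].

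**Theorem 2.** *Every box space of a residually finite hyperbolic group coarsely embeds into a UMD Banach space.*

The problem of which expanders are super-expanders is discussed in [MN1, Pi, LS]. Theorem 2 shows that even property (T) is not enough. Box spaces of cocompact lattices in $Sp(n,1)$, $n\geq 2$, have the geometric property (T) of Willett and Yu [WY], and so they admit no fibred coarse embedding into Hilbert space. They nevertheless embed into UMD spaces.

**Corollary 2.** *Let $X$ be a box space of a cocompact lattice in a connected, non-compact, centre-free simple Lie group $G$. The following are equivalent:*

*i) $G$ has real rank one;*

*ii) $X$ coarsely embeds into a UMD space;*

*iii) $X$ coarsely embeds into a uniformly convex Banach space.*

The proof of Theorem 2 starts from a discrete analogue of the uniformly bounded representations of Pytlik–Szwarc [PS] and Boucher–Špakula [BS]. As in proofs of weak amenability [Oz], a contour integral then produces finitely supported functions. These are transferred to finite quotients by a stopping time argument.

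Section 2 reduces both theorems to a single scale. Theorem 1 is proved in Section 3, and Theorem 2 in Sections 4 and 5. Section 6 lists some open problems.

## 2. From one scale to all scales

**Lemma 1.** *Let $\mathcal C$ be the class of Hadamard spaces, or the class of Banach spaces with UMD constant at most $\beta$. Let $(X_j)$ be finite connected graphs. Suppose that for every $M$ there is $R$ with the following property: all but finitely many $X_j$ admit a 1-Lipschitz map to a member of $\mathcal C$ which sends pairs at distance $>R$ to pairs at distance $\ge M$. Then the coarse disjoint union of the $X_j$ coarsely embeds into a member of $\mathcal C$.*

**Proof:** Enlarging $R$ beyond the diameters of the exceptional graphs, we may assume that there are no exceptions. Take the maps $\varphi_{j,i}:X_j\to Z_{j,i}$ for $M=4^i$, $i\geq1$, and rescale $Z_{j,i}$ by $2^{-i}$. Fix a vertex of $X_j$ and use its image as base point of $Z_{j,i}$.

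The $\ell^2$-sum of all the $Z_{j,i}$ and a line belongs to $\mathcal C$. Send $x\in X_j$ to the point with coordinates $\varphi_{j,i}(x)$ in $Z_{j,i}$, coordinate $j^2$ in the line, and base points elsewhere. This map is 1-Lipschitz on each $X_j$, and it separates sufficiently distant points of $X_j$ by $2^i$, uniformly in $j$. The last coordinate separates the components. □

## 3. Hadamard spaces

### 3.1. The main lemma

A function $w$ is **$\lambda$-semiconvex** if $w(c(t))+\lambda t^2/2$ is convex along every unit speed geodesic $c$.

**Definition 1.** An **$\varepsilon$-model** for a marked group $(\Gamma,S)$ consists of an isometric action on a Hadamard space $Y$, a subset $K\subset Y$, a point $y_0\in K$ and a $\Gamma$-invariant function $w:Y\to\mathbb R$ such that:

1. $d(y_0,sy_0)\le\varepsilon$ for $s\in S$;
2. $w$ is 1-Lipschitz and 1-semiconvex, and $w(y_0)\le0$;
3. the translates of $K$ cover $U=\{w<1\}$;
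4. if $V$ is the open 1-neighbourhood of $K$, then $\Phi=\{g\in\Gamma:gV\cap V\ne\emptyset\}$ is finite.

We use three known results.

- **(A)** [LySt] There is a constant $\kappa_0$ with the following property. If $B$ is a Hadamard space and $f:B\to[-1,1]$ is Lipschitz and 2-semiconvex, then the length metric $e^f\,ds$ on $B$ is locally CAT($\kappa_0$).
- **(B)** ([AKP]; see [Bo] for locally compact spaces) A complete, locally CAT($\kappa$) length space, $\kappa>0$, is CAT($\kappa$) if every loop shorter than $2\pi/\sqrt\kappa$ contracts through such loops.
- **(C)** (Berestovskii; [BH, II.3.14]) The Euclidean cone over a complete CAT(1) space is a Hadamard space.

**Lemma 2.** *Suppose that $\Gamma$ has an $\varepsilon$-model with $\varepsilon\le1/2$. There are a number $R$ and a neighbourhood of $\Gamma$ in the space of marked groups such that every $G$ in this neighbourhood admits a $C\varepsilon$-Lipschitz map $\varphi$ to a Hadamard space, with $d(\varphi(x),\varphi(x'))=2$ whenever $d(x,x')>R$. The constant $C$ is absolute.*

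**Proof:** *The conformal change.* Put $r=\min(1,1-w)$. This function is 1-Lipschitz, positive exactly on $U$, and $-r$ is 1-semiconvex. Give $U$ the length element $ds/r$, and call the resulting lengths *new lengths*.

Fix $y\in U$. Let $r_0=r(y)$, and let $B_y$ be the closed ball of radius $r_0/2$ around $y$ in $Y$. It is a Hadamard space, on which $r_0/2\le r\le3r_0/2$. Therefore:

$$\text{a path from }y\text{ of new length}<1/3\text{ stays in }B_y.\tag{1}$$

Along unit speed geodesics we have $(-\log r)''\ge-1/r$ in the sense of distributions. So, after $B_y$ is rescaled by $1/r_0$, the function $f=\log(r_0/r)$ is Lipschitz and 2-semiconvex, with values in $[-1,1]$. Since $ds/r=e^f\,ds/r_0$, result (A) shows that $U$ is locally CAT($\kappa_0$).

A loop at $y$ of new length less than $1/4$ stays within distance $3r_0/16$ of $y$ in $Y$. Contract it towards $y$ with ratio $t\in[0,1]$ along the geodesics of $Y$. By convexity, its speed in $Y$ is multiplied by at most $t$. The function $\log r$ is $2/r_0$-Lipschitz on $B_y$, so it changes by at most $1-t$. Hence the new length is multiplied by at most $te^{1-t}\le1$.

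*Gluing.* If $G$ is close enough to $\Gamma$, there is an injection $h\mapsto\bar h$ from $\Phi^2$ to $G$ which respects the generators and satisfies $\overline{hh'}=\bar h\bar h'$ for $h,h'\in\Phi$. On $G\times(V\cap U)$ declare

$$(x,hy)\sim(x\bar h,y)\qquad\text{whenever } y,hy\in V\cap U.$$

This is an equivalence relation. Let $\Sigma$ be the quotient. The charts $y\mapsto[x,y]$ are injective and open, and the transition maps are given by elements of $\Gamma$. So new lengths make sense in $\Sigma$.

By condition 3, every point of $\Sigma$ has the form $[x,y]$ with $y\in K$, and then $B_y\subset V\cap U$. The set $[x,B_y]$ is closed in $\Sigma$: its trace on any other chart is the trace of a translate of $B_y$, or is empty. Thus (1) holds in $\Sigma$, with $[x,B_y]$ in place of $B_y$.

Consequently each component of $\Sigma$ is a complete, locally CAT($\kappa_0$) length space, in which loops shorter than $1/4$ contract without getting longer. By (B), it is CAT($\kappa$) for $\kappa=\max(\kappa_0,64\pi^2)$.

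*The cone.* We have $r(y_0)=1$ and $[x\bar s,y_0]=[x,sy_0]$ for $s\in S$. So adjacent elements of $G$ give points at distance at most $\varepsilon/(1-\varepsilon)\le2\varepsilon$. In particular, all the points $[x,y_0]$ lie in one component $\Sigma_0$. By (1), if $[x,y_0]$ and $[x',y_0]$ are at distance less than $1/3$, then $x'\in x\bar\Phi$.

Rescale $\Sigma_0$ by $\sqrt\kappa$ and take its Euclidean cone, a Hadamard space by (C). Let $\varphi(x)$ be the point over $[x,y_0]$ at distance 1 from the apex. Then $\varphi$ is $2\sqrt\kappa\,\varepsilon$-Lipschitz. Since $\sqrt\kappa/3>\pi$, we get $d(\varphi(x),\varphi(x'))=2$ unless $x'\in x\bar\Phi$. Let $R$ be the largest word length in $\Phi$. □

### 3.2. Construction of models

**Proposition 1.** *A finitely generated group satisfying (a), (b) or (c) of Theorem 1 has an $\varepsilon$-model for every $\varepsilon>0$.*

**Proof:** (b) Take a proper affine isometric action on a Hilbert space, rescaled so that condition 1 holds. Let $D$ be the distance to the orbit $\Gamma y_0$. Its Lasry–Lions regularization

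$$w(y)=\sup_z\left(D(z)-\tfrac12\|y-z\|^2\right)-\tfrac12$$

is invariant, 1-Lipschitz and 1-semiconvex, with $D-\frac12\le w\le D$. Take for $K$ the ball of radius $3/2$ around $y_0$.

(c) Let $D$ again be the distance to the orbit. Put $b=4\delta$ and $v(y)=-b^{-1}\log\sum_g e^{-bd(y,gy_0)}$. If $d(y,g_0y_0)\le D(y)+1$, then

$$d(y,gy_0)\ge \tfrac12D(y)+\tfrac14\big(d(g_0y_0,gy_0)-1\big)\quad\text{for all } g.$$

Hence $D/2-\text{const}\le v\le D$. The functions $d(\cdot,gy_0)$ are convex and 1-Lipschitz. Differentiating twice along a geodesic shows that $v$ is 1-Lipschitz and $b$-semiconvex. Rescale the metric by a factor $\lambda\le b$ small enough for condition 1. Take $w=\lambda^2v/b$, and let $K$ be a large ball.

(a) We may assume that $\Gamma\le SL_n(A)$, where $A$ is a finitely generated domain with fraction field $\mathbb K$. We use the following result of Guentner, Tessera and Yu [GTY, §3.1], which refines [GHW].

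> There are finitely many discrete valuations $v_i$ on $\mathbb K$ with the following property. For every $k$ there are finitely many embeddings $\sigma_l:\mathbb K\to\mathbb C$ (none in positive characteristic) such that, for every $t$, only finitely many $a\in A$ satisfy $v_i(a)\ge-k$ for all $i$ and $|\sigma_l(a)|\le t$ for all $l$.

Let $(Y_0,d_0)$ be the product of the Bruhat–Tits buildings of $SL_n(\mathbb K)$ for the $v_i$. Given the $\sigma_l$, let $(Y_1,d_1)$ be the product of the corresponding copies of $SL_n(\mathbb C)/SU(n)$. Let $y_0$ be the standard base point of $Y=Y_0\times Y_1$. A bound on the displacement of $y_0$ gives a bound on matrix entries. So for every $T_0$ we can choose $Y_1$ such that, for every $T_1$,

$$\{g\in\Gamma: d_0(y_0,gy_0)\le T_0,\ d_1(y_0,gy_0)\le T_1\}\quad\text{is finite.}\tag{2}$$

We need a smoothing on each factor. In the model apartment of $Y_0$, choose a smooth partition of unity $(\chi_v)$, indexed by the vertices, subordinate to their open stars and equivariant under the affine Weyl group. Transport it to each chamber of $Y_0$ by the type-preserving identification. This gives a $\Gamma$-equivariant partition of unity $(\chi_v)$ on $Y_0$. On any apartment it restricts to the model one, and the $\chi_v$ with $v$ outside that apartment vanish there. On $Y_1$, choose a smooth invariant probability kernel $\chi(y,z)\,dz$ supported on $d_1(y,z)\le1$.

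For parameters $R_0,R_1$ and $y=(y^0,y^1)\in Y$, put

$$D(y)=\inf_{g\in\Gamma}\max\left(\frac{d_0(y,gy_0)}{R_0},\frac{d_1(y,gy_0)}{R_1}\right),\qquad \tilde w(y)=\sum_v\chi_v(y^0)\int\chi(y^1,z)D(v,z)\,dz.$$

The function $D$ is $1/R_i$-Lipschitz in the factor $Y_i$. Consider a geodesic of $Y$ with speeds $\alpha_0,\alpha_1$ in the two factors. Its first component lies in an apartment, so $\tilde w$ is smooth along it. The derivatives of each kernel have total mass zero, and therefore

$$|\tilde w-D|\le\frac{C_0}{R_0}+\frac{C_1}{R_1},\qquad|\tilde w'|\le\frac{C_0\alpha_0}{R_0}+\frac{C_1\alpha_1}{R_1},\qquad|\tilde w''|\le\frac{C_0\alpha_0^2}{R_0}+\frac{C_1(\alpha_0\alpha_1+\alpha_1^2)}{R_1}.$$

Here $C_0\geq1$ depends only on $Y_0$, while $C_1\geq 1$ depends on $Y_0$ and $Y_1$.

Now make the following choices, in this order:

- $\lambda_0\le1$ such that $\lambda_0d_0(y_0,sy_0)\le\varepsilon/2$ for $s\in S$;
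- $R_0=4C_0/\lambda_0^2$;
- $Y_1$ satisfying (2) for $T_0=4R_0+2/\lambda_0$;
- $\lambda_1\le1$ such that $\lambda_1d_1(y_0,sy_0)\le\varepsilon/2$ for $s\in S$;
- $R_1=8C_1/(\lambda_0\lambda_1)^2$.

Give $Y$ the metric $(\lambda_0^2d_0^2+\lambda_1^2d_1^2)^{1/2}$. Then $w=\tilde w-\frac12$ is 1-Lipschitz and 1-semiconvex, and $D-1\le w\le D$. Conditions 1–3 hold with

$$K=\{y:d_0(y,y_0)\le2R_0,\ d_1(y,y_0)\le2R_1\},$$

and condition 4 follows from (2). □

**Proof of Theorem 1:** Fix $\varepsilon\le1/2$. By Proposition 1, Lemma 2 applies to each accumulation point of $(G_j)$. These points form a compact set, so finitely many of the resulting neighbourhoods contain all but finitely many $G_j$. Take the largest of the corresponding numbers $R$, and rescale the targets by $1/(C\varepsilon)$. This is the hypothesis of Lemma 1 with $M=2/(C\varepsilon)$. □

**Proof of Corollary 1:** In (1), the quotients converge to the group itself. In (2), each accumulation point embeds into $GL_n$ of an ultraproduct of the $\mathbb K_j$. In (3), each accumulation point is an infinite quotient of $SL_n(\mathbb Z)$. By Margulis' normal subgroup theorem it is $SL_n(\mathbb Z)$ or $PSL_n(\mathbb Z)$, and both are linear. □

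## 4. Norms on hyperbolic groups

From now on, $\Gamma$ is a hyperbolic group with word metric $d$, and $x\sim y$ means $d(x,y)=1$. The letter $C$ denotes constants depending only on $\Gamma$ and its generating set.

### 4.1. Twisted Dirichlet norms

Mineyev and Yu [MY, Proposition 4, Theorem 6, Proposition 8] constructed functions $\rho_o:\Gamma\to[0,\infty)$, $o\in\Gamma$, with $\rho_{go}(gx)=\rho_o(x)$ and the following properties, for some $a,C_0>0$ and $0<\nu<1$:

- **(ρ1)** $\rho_o(o)=0$, $\rho_o(x)\ge a\,d(o,x)$, and $\rho_o$ is $C_0$-Lipschitz;
- **(ρ2)** $\rho_o(x)-\rho_o(y)\ge a\,d(y,x)-C_0$ if $y$ lies on a geodesic from $o$ to $x$;
- **(ρ3)** $|\rho_o(y)-\rho_o(x)-\rho_{o'}(y)+\rho_{o'}(x)|\le C_0\nu^{4d(o,y)}$ if $o\sim o'$ and $x\sim y$.

Fix $s_1\in(0,1]$ with $e^{C_0s_1}\le1/\nu$. Then fix $p\ge2$ so large that $\theta(x)=\nu^{p\,d(e,x)}$ and $e^{-pas_1d(e,x)/2}$ are summable over $\Gamma$. Let $q=p/(p-1)$.

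Consider $s\in\mathbb C$ with $0<|s|\le s_1$ and $\sigma:=\operatorname{Re}s\ge|s|/2$. For $F:\Gamma\to\mathbb C$ and $x\sim y$, put

$$D_oF(x,y)=e^{s(\rho_o(y)-\rho_o(x))}F(y)-F(x).$$

Define an energy density and a norm by

$$E_{s,o}F(x)=\sum_{y\sim x}|D_oF(x,y)|^p+\sigma^{p-1}|F(o)|^p\,1_{x=o},\qquad\|F\|_{s,o}^p=\sum_xE_{s,o}F(x).$$

**Lemma 3.** *If $\|F\|_{s,o}<\infty$, then:*

*i) $\sup|F|\le C\sigma^{-1/q}\|F\|_{s,o}$ and $\operatorname{Lip}(F)\le C\|F\|_{s,o}$;*

*ii) $\|F\|_{s,o'}\le C\|F\|_{s,o}$ for every $o'$;*

*iii) $\sup_{o'}\sum_{x\notin B(o,r)}E_{s,o'}F(x)\to0$ as $r\to\infty$.*

**Proof:** Let $h(x)=\max_{y\sim x}|D_oF(x,y)|$. Along any path $x_0,\dots,x_n$,

$$F(x_n)=e^{s(\rho_o(x_0)-\rho_o(x_n))}F(x_0)+\sum_{i<n}e^{s(\rho_o(x_i)-\rho_o(x_n))}D_oF(x_i,x_{i+1}).\tag{3}$$

For a geodesic $\gamma=(x_i)$ starting at $o$, property (ρ2) gives

$$|F(x_n)|\le C\Big(e^{-a\sigma n}|F(o)|+\sum_{i<n}e^{-a\sigma(n-i)}h(x_i)\Big).\tag{4}$$

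Hölder's inequality yields the bound on $\sup|F|$. The Lipschitz bound follows, because $|F(y)-F(x)|\le h(x)+C\sigma|F(y)|$ for $x\sim y$.

Put $u_\gamma=h^p+\sigma^p|F|^p1_\gamma$. By (4) and Young's inequality, $\|u_\gamma\|_1\le C\|F\|_{s,o}^p$. Since $d(o,x_i)=i$, inequality (4) also shows that $F$ vanishes at infinity, and that the mass of $u_\gamma$ outside $B(o,r)$ tends to 0 uniformly in $\gamma$.

Now let $\gamma$ end at $o'$. For any $b,y$, apply (3) to a geodesic $[b,y]$. The choice of $s_1$ gives

$$|F(y)|\le\nu^{-d(b,y)}\Big(|F(b)|+\sum_{z\in[b,y]}h(z)\Big).$$

Summing (ρ3) along $\gamma$, we obtain for $x\sim y$

$$|D_{o'}F(x,y)-D_oF(x,y)|\le C\sigma\sum_{b\in\gamma}\nu^{4d(b,y)}|F(y)|\le C\sigma\sum_{b\in\gamma}\nu^{2d(b,y)}\Big(|F(b)|+\max_{[b,y]}h\Big).$$

As $\gamma$ is a geodesic, $\sum_{b\in\gamma}\nu^{d(b,y)}\le C$. By Hölder's inequality, the $p$-th power of the right-hand side is at most

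$$C\sigma^p\sum_{b\in\gamma}\nu^{p\,d(b,y)}\Big(|F(b)|^p+\sum_{z\in[b,y]}h(z)^p\Big)\le C\,(u_\gamma*\theta)(y).$$

The last step uses $d(b,y)=d(b,z)+d(z,y)$ and $\theta\in\ell^1$. Therefore

$$E_{s,o'}F(x)\le C\,(u_\gamma*\theta)(x)+\sigma^{p-1}|F(o')|^p\,1_{x=o'}.$$

Together with (i) and the properties of $u_\gamma$ and $F$ noted above, this proves (ii) and (iii). □

### 4.2. Finitely supported functions

Let $C_c(\Gamma)$ be the space of finitely supported complex functions, on which $\Gamma$ acts by left translation.

**Proposition 2.** *For every $M\ge1$ there are $\Lambda\ge2$ and norms $|\cdot|_o$ on $C_c(\Gamma)$, $o\in\Gamma$, such that:*

1. *$|gF|_{go}=|F|_o$ and $|F|_{o'}\le C|F|_o$;*
2. *$(C_c(\Gamma),|\cdot|_o)$ is isometric to a quotient of a subspace of an $L^p$-space;*
3. *$\operatorname{Lip}(F)\le C|F|_o$ and $\|F\|_p\le\Lambda|F|_o$;*
4. *some $F_0\in C_c(\Gamma)$ has $F_0(e)=1$ and $|F_0|_e\le1/M$;*
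5. *for all $k,L$ there is $\Delta(k,L)>2L$ with the following property. If at most $k$ points $c_i$ are at mutual distances $\ge\Delta(k,L)$, and $F_i$ is supported in $B(c_i,L)$, then $|\sum F_i|_o^p\le C\sum|F_i|_{c_i}^p$ for every $o$.*

*The constant $C$ does not depend on $M$.*

**Proof:** Let $\mathcal Z\subset\mathbb C$ be the union of the two half-lines leaving 1 in the directions $e^{\pm i\pi/3}$. Deforming the contour in the Fourier integral of a Gaussian gives, for $t\ge0$,

$$e^{-t^2}=\frac1{2i\sqrt\pi}\int_{\mathcal Z}e^{\zeta^2/4-\zeta t}\,d\zeta=\int_{\mathcal Z}\omega(\zeta)e^{-\zeta t}\,dm(\zeta).$$

Here $m$ is a probability measure with finite moments, and $|\omega|$ is constant. On $\mathcal Z$ we have $\operatorname{Re}\zeta\ge\max(1,|\zeta|/2)$.

Given $R$, let $\mathcal Z_R=\{\zeta\in\mathcal Z:|\zeta|\le s_1R\}$. A *representation* $u$ of $F\in C_c(\Gamma)$ is a pointwise decomposition

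$$F=\int_{\mathcal Z_R}F_\zeta\,dm(\zeta)+F_\infty$$

for which the following density is summable:

$$E_ou(x)=\int_{\mathcal Z_R}E_{\zeta/R,o}F_\zeta(x)\,dm(\zeta)+|F_\infty(x)|^p+\Lambda^{-p}|F(x)|^p.$$

By Lemma 3, the first integral then converges absolutely, and the notion does not depend on $o$. Define $|F|_o^p=\inf_u\sum_xE_ou(x)$.

The number $E_ou(x)$ is the $p$-th power of the norm of a vector $J_ou(x)$ in an $L^p$-space, and this vector depends linearly on $u$. This gives (2). Properties (1) and (3) follow from Lemma 3.

For (4), take $F_\zeta=\omega(\zeta)e^{-\zeta\rho_e/R}$. Its twisted differential at the base point $e$ vanishes, so $\int\|F_\zeta\|^p_{\zeta/R,e}\,dm\le CR^{1-p}$. Moreover,

$$\Big|e^{-\rho_e^2/R^2}-\int_{\mathcal Z_R}F_\zeta\,dm\Big|\le C\,m(\mathcal Z\setminus\mathcal Z_R)\,e^{-s_1\rho_e/2},$$

and the right-hand side tends to 0 in $\ell^p$ as $R\to\infty$. First choose $R$ large. Then let $F_0$ be the restriction of $e^{-\rho_e^2/R^2}\in\ell^p$ to a large ball, absorbing the tail into $F_\infty$. Finally choose $\Lambda$ large. All three terms in the energy of $F_0$ are then as small as we wish.

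For (5), choose a finite $1/k$-net in the $|\cdot|_e$-unit sphere of the functions supported in $B(e,L)$. For each element of the net, fix a representation $u$ with $\sum_x E_eu(x)\le2$. By Lemma 3 and dominated convergence, there is $r$ such that, for all these $u$ and all $o$,

$$\sum_xE_ou(x)\le C,\qquad\sum_{x\notin B(e,r)}E_ou(x)\le k^{-p}.$$

Take $\Delta(k,L)>2\max(r,L)$, and put $a_i=|F_i|_{c_i}$. By (1), replacing each $F_i$ by $a_i$ times the $c_i$-translate of a nearby net element changes the sum by at most $C\max a_i$. Let $u_i$ be the representation of that net element. The vector $J_o(\sum a_i\,c_iu_i)$ is a sum of pieces of norm at most $Ca_i$ supported on the disjoint balls $B(c_i,r)$, plus an error of norm at most $\max a_i$. This proves (5). □

## 5. UMD norms on finite quotients

It suffices to test the UMD property on finite dyadic martingales [HNVW, Chapter 4]. We write $f=\sum_t d_t$ for such a martingale, starting at $f_0=0$, with partial sums $f_t$. We write $g=\sum_t\epsilon_td_t$ for a transform of $f$ by fixed signs. The UMD property does not depend on the exponent in $(1,\infty)$ used to define it. It holds in $L^p$ and passes to subspaces, quotients and duals, with control of the constants.

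### 5.1. Families of balls

Fix $M$ and the norms of Proposition 2. Let $\pi:\Gamma\to X$ be a finite quotient, assumed injective on all the balls considered below. For $f\in\mathbb C^X$ and $F\in C_c(\Gamma)$, write $\langle f,F\rangle=\sum_{x\in\Gamma}f(\pi x)F(x)$. For $c\in X$ with lift $\tilde c$, define

$$H_{c,L}(f)=\sup\{|\langle f,F\rangle|:\operatorname{supp}F\subset B(\tilde c,L),\ |F|_{\tilde c}\le1\}.$$

By Proposition 2, this seminorm does not depend on the lift, and its UMD constant is at most $C$.

A **$(k,L)$-family** is a set of at most $k$ points of $X$ at mutual distances $\ge\Delta(k,L)$. Put

$$N_n(f)=\max\Big\{\Big(\sum_{c\in\mathcal F}H_{c,L}(f)^q\Big)^{1/q}:\mathcal F\text{ is a }(k,L)\text{-family},\ k,L\le n\Big\}.$$

The balls of radius $L$ around the points of a family are disjoint. So Proposition 2(3) gives

$$N_n(f)\le\Lambda\|f\|_q,\qquad N_n(\delta_x-\delta_y)\le C\quad\text{for }x\sim y.\tag{5}$$

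We do not control the UMD constant of $N_n$. However, $N_n$ satisfies the UMD inequality if $n$ is allowed to increase on the right-hand side.

**Lemma 4.** *For every $n$ there is $n'\ge n$, independent of $X$, with the following property. Suppose that $\pi$ is injective on balls of radius $n'+1$. If $f$ is a martingale in $\mathbb C^X$ with $\|f\|_q\le2$ everywhere, then*

$$\mathbb E\,N_n(g)^q\le C\big(1+\mathbb E\,N_{n'}(f)^q\big).$$

**Proof:** Let $\delta=1/(n\Lambda|B(e,n)|)$ and $\eta=\Lambda^{-2q}$. Call $x\in X$ *active at time $t$* if $|f_t(x)|+|g_t(x)|\ge\delta$. Let $A$ be the random set of vertices that are active at some time. The scalar inequalities of Doob and Burkholder give $\mathbb E|A|\le C\delta^{-q}$. So there is $k$, independent of $f$ and $X$, with $\mathbb P(|A|>k)\le\eta$.

*Choosing a scale.* Put $\ell_1=1$ and $\ell_{i+1}=\Delta(k,\ell_i+2n)+2\ell_i+2n$. Fix an integer $T\ge k^2/\eta$. When $|A|\le k$, at most $k^2$ of the intervals $(\ell_i,\ell_{i+1}]$ contain a distance between two points of $A$. Hence, for some $i\le T$, the event

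$$\Omega_0=\{|A|\le k,\text{ and no distance between points of }A\text{ lies in }(\ell_i,\ell_{i+1}]\}$$

has probability at least $1-2\eta$. Write $\ell=\ell_i$, $\ell^+=\ell_{i+1}$ and $L'=\ell+2n$. Set $n'=\max(k,\ell_T+2n)$.

*Choosing centres.* At each time $t$, examine the active vertices in a fixed order. Make $x$ a *centre*, with birth time $\tau_x=t$, if there are fewer than $k$ centres so far and $x$ is at distance $>\ell^+$ from all of them. Each $\tau_x$ is a stopping time, and the centres always form a $(k,L')$-family.

On $\Omega_0$, a vertex active at time $t$ is within distance $\ell$ of a centre born by time $t$. It follows that no vertex of $B(c,L')$ is active before the birth of a centre $c$. Indeed, such a vertex would give an earlier centre within distance $L'+\ell\le\ell^+$ of $c$.

For a centre $c$ with birth time $\tau=\tau_c$, put

$$g^c=\epsilon_\tau f_\tau+\sum_{t>\tau}\epsilon_td_t.$$

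Then $g-g^c=g_{\tau-1}-\epsilon_\tau f_{\tau-1}$. Thus, on $\Omega_0$, we have $|g-g^c|<\delta$ on $B(c,L')$.

For each $c\in X$ and each $t$, apply the UMD inequality for $H_{c,L'}$ on the time-$t$ atoms contained in $\{\tau_c=t\}$. Summing over $t$ and $c$ gives

$$\mathbb E\sum_{c\text{ centre}}H_{c,L'}(g^c)^q\le C\,\mathbb E\sum_{c\text{ centre}}H_{c,L'}(f)^q\le C\,\mathbb E\,N_{n'}(f)^q.\tag{6}$$

*The estimate on $\Omega_0$.* By duality, $N_n(g)=|\sum_j\langle g,F_j\rangle|$ for some functions $F_j$ with the following properties. They are supported in balls $B(\tilde b_j,L)$, where $(b_j)$ is a $(k_0,L)$-family with $k_0,L\le n$, and $\sum_j|F_j|^p_{\tilde b_j}\le1$. Note that $\delta\sum_j\|F_j\|_1\le1$.

If $B(b_j,L)$ misses $A$, then $|g|<\delta$ on this ball. Otherwise $d(b_j,c)\le\ell+L$ for some centre $c$, and we assign $j$ to $c$. After a deck transformation, $F_j$ is then supported in $B(\tilde c,L')$.

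Let $F^c$ be the sum of the $F_j$ assigned to $c$. The points $\tilde b_j$ are at mutual distances $\geq\Delta(k_0,L)$, so Proposition 2(5) gives $\sum_c|F^c|^p_{\tilde c}\le C$. Hence, on $\Omega_0$,

$$N_n(g)\le1+\sum_c|\langle g^c,F^c\rangle|\le1+C\Big(\sum_cH_{c,L'}(g^c)^q\Big)^{1/q}.\tag{7}$$

*The estimate off $\Omega_0$.* Since $\ell^q$ is UMD, $\mathbb E\|g\|_q^{2q}\le C$. By (5) and the Cauchy–Schwarz inequality, the complement of $\Omega_0$ contributes at most $C\Lambda^q\sqrt{2\eta}\le C$ to $\mathbb E\,N_n(g)^q$. Combining this with (6) and (7) proves the lemma. □

### 5.2. Proof of Theorem 2

The next lemma is Burkholder's good-$\lambda$ argument [Bu].

**Lemma 5.** *Let $K\ge1$. Suppose that, in some normed space, $\mathbb E\|g\|\le K$ whenever $\|f\|\le1$ everywhere. Then the UMD constant is at most $300K$.*

**Proof:** Stars denote maxima of norms over time. Let $f$ be arbitrary, $\lambda>0$ and $\varepsilon=1/(25K)$. Let $\tau$ be the first time at which $\|g_t\|>\lambda$. Let $\tau'$ be the first time at which $\|f_t\|>\varepsilon\lambda$ or $\|d_{t+1}\|>\varepsilon\lambda$. This is a stopping time, because the martingale is dyadic.

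The martingale $\sum_{\tau<t\le\tau'}d_t$ is bounded by $3\varepsilon\lambda$. If $g^*>2\lambda$ and $\max(f^*,d^*)\le\varepsilon\lambda$, its transform exceeds $(1-\varepsilon)\lambda$ in norm at some time. Apply the hypothesis and Doob's weak inequality conditionally at time $\tau$:

$$\mathbb P\big(g^*>2\lambda,\ \max(f^*,d^*)\le\varepsilon\lambda\big)\le\frac{3\varepsilon K}{1-\varepsilon}\,\mathbb P(g^*>\lambda)\le\frac18\,\mathbb P(g^*>\lambda).$$

Integrating against $2\lambda\,d\lambda$ gives $\frac18\mathbb E(g^*)^2\le\varepsilon^{-2}\,\mathbb E\max(f^*,d^*)^2$. Conclude with $d^*\le2f^*$ and Doob's $L^2$ inequality. □

**Proof of Theorem 2:** Fix $M$. Choose $n_0\geq1$ such that $F_0$ is supported in $B(e,n_0)$, and define $n_{j+1}=n_j'$ by Lemma 4. Let $J$ be the least integer with $2^J\ge\Lambda^q$. For all but finitely many components $X$ of the box space, $\pi$ is injective on balls of radius $n_J+1$. For such $X$, define a norm on $\mathbb C^X$ by

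$$\|f\|^q=\sum_{j<J}2^{-j}N_{n_j}(f)^q+2^{-J}\Lambda^q\|f\|_q^q.$$

By (5), we have $\|\delta_x-\delta_y\|\le C$ for $x\sim y$. If $d(x,y)>n_0$, testing against a translate of $F_0$ gives $\|\delta_x-\delta_y\|\ge M$.

Let $f$ be a martingale with $\|f\|\le1$ everywhere. Since $2^{-J}\Lambda^q>1/2$, we have $\|f\|_q\le2$. Lemma 4 and the UMD property of $\ell^q$ give

$$\mathbb E\|g\|^q\le C\sum_{j<J}2^{-j}\big(1+\mathbb E\,N_{n_{j+1}}(f)^q\big)+C\le C\big(1+\mathbb E\|f\|^q\big)\le C.$$

For the term $j=J-1$ we used $N_{n_J}(f)\le\Lambda\|f\|_q$.

By Lemma 5, the UMD constant of $(\mathbb C^X,\|\cdot\|)$ is bounded independently of $M$ and $X$. Lemma 1, applied to the maps $x\mapsto\delta_x/C$, completes the proof. □

**Proof of Corollary 2:** A cocompact lattice of rank one is hyperbolic, so (i) implies (ii) by Theorem 2. A UMD space has an equivalent uniformly convex norm, so (ii) implies (iii). In higher rank, $X$ is a super-expander by [LS, Corollary C], and so it embeds coarsely into no uniformly convex space [MN1, §1.1]. Thus (iii) implies (i). □

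## 6. Open problems

- Suppose that a residually finite group acts metrically properly on a Hadamard space, with no condition on the growth of orbits. Do its box spaces coarsely embed into a Hadamard space?
- Does Corollary 1(2) remain true when $n$ is unbounded? This is Gromov's question for Cayley graphs.
- Does Corollary 2 hold for non-uniform lattices, in particular those of $Sp(n,1)$?
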